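\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\OO{{\mathcal O}}
\def\A{{\mathcal A}}
\def\E{{\mathcal E}}
\def\J{{\mathcal J}}
\def\s{{\mathfrak s}}
\def\kk{{\Bbbk}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\End{\operatorname{End}}
\newcommand\Res{\operatorname{Res}}
\newcommand\Pico{\operatorname{Pic}^0}
\newcommand\codim{\operatorname{codim}}
\newcommand\mult{\operatorname{mult}}
\newcommand\tr{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem*{introdeff}{Definition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{coralpha}[thmalpha]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{term}[thm]{Terminology/Notation}
\newtheorem{hyp}[thm]{Hypothesis}

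\begin{document}

\title[Pluricanonical maps and local systems]{On the pluricanonical maps of varieties with a generically large local system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Chen--Hacon, the pluricanonical maps of a variety of general type and maximal Albanese dimension are birational beyond a bound which does not depend on the dimension. These are the varieties of general type carrying a generically large local system of rank one. We prove that the same holds in every rank: if a variety of general type carries a generically large complex local system of rank $r$, then its $m$-canonical map is birational for all $m\ge m(r)$. For an arbitrary local system the bound depends only on the rank and on the dimension of the Shafarevich fibres. The main step is a lower bound, linear in the dimension, for the Seshadri constants of period images. It is proved by combining the Ax--Schanuel theorem, the height gap theorem and a cup-length argument.
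\end{abstract}

\maketitle

\section{Introduction}

Given a variety of general type $X$, let $m(X)$ be the least positive integer such that $|mK_X|$ defines a birational map for every $m\ge m(X)$. By the theorem of Hacon--McKernan, Takayama and Tsuji (\cite{HM,T2,Ts}), $m(X)$ is bounded in terms of $\dim X$. Any such bound grows at least doubly exponentially (\cite{ETW}).

For varieties of \emph{maximal Albanese dimension} the dimension plays no role. Chen--Hacon (\cite{CH1}) proved that their $6$-canonical map is birational, and Jiang--Lahoz--Tirabassi (\cite{JLT}) obtained the optimal bound $m(X)\le 3$, the same as for curves. The borderline case of the bicanonical map was studied by Barja--Lahoz--Naranjo--Pareschi (\cite{BLNP}). All these results are proved by twisting with the line bundles of $\Pico X$.

Having maximal Albanese dimension is a condition on the characters of $\pi_1(X)$, and it makes sense for representations of any rank.

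\begin{introdeff}[cf. Campana \cite{Ca}, Koll\'ar \cite{K2}]
Let $\rho:\pi_1(X)\to\GL_r(\CC)$ be a representation. The \emph{monodromy} $\rho(Z)$ of an irreducible subvariety $Z$ is the image under $\rho$ of the fundamental group of its normalization. We denote by $d(\rho)$ the maximal dimension of a subvariety with finite monodromy through a very general point of $X$. If $d(\rho)=0$, then $\rho$ is called \emph{generically large}.
\end{introdeff}

Thus $X$ has maximal Albanese dimension if and only if it has a generically large representation of rank one. In higher rank one finds, among others, the subvarieties of locally symmetric varieties and their ramified covers, for which $\Pico X$ is often trivial. The question is then: \emph{is the existence of a bound independent of the dimension a property of abelian varieties, or a property of the fundamental group?} For varieties of general type with generically large algebraic fundamental group, Koll\'ar (\cite{K2}) proved that $P_m(X)>0$ for $m\ge2$, and bounded $m(X)$ by an exponential function of $\dim X$. We know of no earlier bound, valid in arbitrary rank, which is independent of the dimension. Our result is the following.

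\begin{thmalpha}\label{A}
For all $r\ge1$ and $d\ge0$ there is an integer $m(r,d)$ with the following property. Let $X$ be a smooth complex projective variety of general type, of any dimension, with a representation $\rho:\pi_1(X)\to\GL_r(\CC)$ such that $d(\rho)\le d$. Then the $m$-canonical map of $X$ is birational for all $m\ge m(r,d)$.
\end{thmalpha}

The representation is not assumed to be semisimple, and its image is not assumed to be discrete or torsion-free. The case $d=0$ is the non-abelian version of the theorem of Chen--Hacon.

\begin{coralpha}\label{B}
If a variety of general type $X$ has a generically large representation of rank $r$, then $m(X)$ is bounded in terms of $r$ alone. This applies in particular if $\pi_1(X)$ embeds in $\GL_r(\CC)$ and the universal cover of $X$ has no positive-dimensional compact subvariety through a very general point.
\end{coralpha}

When $\rho$ is generically large with solvable image of derived length $\ell$, the proof gives $m(X)\le 6\ell+4$ (Proposition \ref{solvable}). In general our constants are not explicit, and we do not know whether the dependence on $r$ is necessary.

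The proof is an induction on the Zariski closure of the image of $\rho$. The results taken from the literature are stated in \S2. In \S3 we prove three criteria comparing $m(X)$ with the same invariant of a fibre or of a cover. They are based on ideas of Koll\'ar and on the continuous global generation of Pareschi--Popa, used as in \cite{CH2} and \cite[\S4]{BLNP}.

The essential difficulty is treated in \S4. It is the case of a variation of Hodge structure defined over the integers of a number field $\kk$. The rank is fixed, but $[\kk:\QQ]$ is not. Therefore neither the dimension of the period image nor the index of a torsion-free subgroup of the monodromy group is bounded. We show that the canonical class of the period image, seen as an orbifold, has Seshadri constant at least proportional to its dimension (Theorem \ref{seshadri}). As in Hwang--To (\cite{HT}), such a bound follows if there is a point with large injectivity radius. Breuillard's height gap theorem gives a Margulis lemma at the required scale, a use of it that goes back to \cite{Br} and \cite{FHR}. This does not by itself prevent a subvariety from lying in the thin part. The new point is that a subvariety of the thin part is covered by boundedly many open sets on which certain volume classes vanish. In large dimension this is incompatible with the Ax--Schanuel theorem.

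In \S5 we put the pieces together, using the alternative between rigid integral and unbounded $p$-adic representations familiar from the work of Simpson, Katzarkov, Zuo and Eyssidieux. The Appendix contains a lemma on symmetric spaces.

A \emph{variety} is smooth, complex and projective unless otherwise stated, while subvarieties are only assumed to be irreducible. A \emph{fibration} is a surjective morphism with connected fibres. We set $m(X)=1$ if $X$ is a point.

\section{Shafarevich maps, positivity and representations}

\subsection{Shafarevich maps}

\begin{term}\label{notation}
Let $\rho$ be a representation of the fundamental group of a normal projective variety. By \cite{Ca,K2} there is a rational fibration, defined and proper on an open set, whose fibre through a very general point is the largest subvariety through that point with finite monodromy. It is the \emph{Shafarevich map} of $\rho$. Its general fibres have dimension $d(\rho)$.

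Given a nef $\QQ$-divisor $H$ on a variety $Y$ and a finite set $Z\subset Y$, the \emph{Seshadri constant} is
$$\varepsilon(H;Z)=\inf_C\frac{H\cdot C}{\sum_{y\in Z}\mult_yC},$$
where $C$ runs over the curves meeting $Z$. It is the largest $t$ such that $H-tE$ is nef on the blow-up of $Z$, with $E$ the exceptional divisor.
\end{term}

\begin{lem}\label{normal}
If $Z\subset X$ passes through a very general point, then $\rho(Z)$ is normalized by a subgroup of finite index of the image of $\rho$.
\end{lem}

\begin{proof}
The subvarieties of $X$ form countably many families, which can be stratified so as to admit simultaneous resolutions. Hence a resolution of $Z$ is a fibre of a smooth projective family $\mathcal Z\to T$ with $\mathcal Z\to X$ dominant. The fundamental group of a fibre has normal image in $\pi_1(\mathcal Z)$, and the image of $\pi_1(\mathcal Z)$ has finite index in $\pi_1(X)$.
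\end{proof}

\subsection{Positivity}

\begin{thm}[Angehrn--Siu, Koll\'ar {\cite[Thm. 5.8]{K3}}]\label{AS}
Let $(X,\Delta)$ be klt, and let $M\equiv K_X+\Delta+N$ be a Cartier divisor, with $N$ ample. Let $c(k)$ be positive numbers with $\sum_{k=1}^{\dim X}k/c(k)\le1$. Assume that $N^k\cdot Z>c(k)^k$ for every subvariety $Z$ of dimension $k>0$ through a point $x$. Then $M$ has a section not vanishing at $x$.
\end{thm}

\begin{thm}[{\cite{HM,T2,Ts}, \cite[Thm. 1.4]{HMX}}]\label{bounded}
(a) There is $j(d)$ such that $m(X)\le j(d)$ for all $X$ of general type with $\dim X\le d$.\\
(b) There is $M(n)$ such that, for every finite group $G$ acting faithfully on a variety of general type $Y$ with $\dim Y\le n$, the space $H^0(Y,M(n)K_Y)^G$ defines a birational map on $Y/G$.
\end{thm}

\begin{thm}[Campana--P\u aun \cite{CP}]\label{CP}
Assume that $K_X$ is pseudoeffective.\\
(a) For every subsheaf $\mathcal F\subset\Omega_X$, the class $K_X-c_1(\mathcal F)$ is pseudoeffective.\\
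(b) If $\OO_X(B)$ is a subsheaf of $\Omega_X^{\otimes N}$, then $NK_X-B$ is pseudoeffective.
\end{thm}

Part (a) is proved in \cite{CP}, and (b) is a known consequence. Indeed, for a movable curve class $\gamma$, part (a) gives $\mu^{\max}_\gamma(\Omega_X)\le K_X\cdot\gamma$. Maximal slopes are additive under tensor products (\cite{GKP}), so $B\cdot\gamma\le NK_X\cdot\gamma$. One concludes by \cite{BDPP}.

\subsection{Representations}

\begin{thm}[{\cite{GS,Ka,Zu,Ey}; see \cite[Thm. H and its proof]{CDY}, \cite[\S2.4]{DW}}]\label{spectral}
Let $S$ be a split simple group over a $p$-adic field $K$, and let $\sigma:\pi_1(X)\to S(K)$ have Zariski dense image. There are a normal finite Galois cover $\pi:X^{sp}\to X$ and distinct sections $\eta_1,\dots,\eta_N\in H^0(X^{sp},\pi^*\Omega_X)$ such that:\\
(a) $N$ is bounded in terms of $\dim S$, and the Galois group permutes the $\eta_i$ faithfully;\\
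(b) a subvariety on which all the $\eta_i$ vanish as $1$-forms has bounded monodromy in $S(K)$.
\end{thm}

The $\eta_i$ are obtained from the pluriharmonic map to the Bruhat--Tits building by means of a fixed finite set of linear forms on an apartment, invariant under the Weyl group. This is the reason for the bound on $N$.

\begin{thm}[Ax--Schanuel; Bakker--Tsimerman {\cite[Thm. 1.1]{BT}}]\label{AxS}
Let $Y$ carry a polarized integral variation of Hodge structure with connected algebraic monodromy group. Let $D\subset\check D$ be the domain associated to this group and its compact dual, and let $\varphi:\widetilde Y\to D$ be the period map. Let $V\subset\check D$ be an algebraic subvariety, and let $U$ be an irreducible component of $\varphi^{-1}(V)$ with $\codim U<\codim V$. Then the image of $U$ in $Y$ lies in a proper weak Mumford--Tate subvariety. In particular it lies in a subvariety $Z$ whose own period map has non-Zariski-dense image in $\check D$.
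\end{thm}

Finally, for a number field $\kk$ and a finite set $\Phi\subset\GL_s(\kk)$, let
$$h(\Phi)=\frac1{[\kk:\QQ]}\sum_v n_v\log^+\max_{\gamma\in\Phi}\|\gamma\|_v,\qquad \hat h(\Phi)=\lim_{j\to\infty}\frac1j\,h(\Phi^j).$$
Here $n_v$ is the local degree at the place $v$, and $\|\cdot\|_v$ is the operator norm. The limit does not change if finitely many of the norms are replaced by equivalent ones.

\begin{thm}[Height gap; Breuillard \cite{Br}]\label{gap}
There is $\epsilon=\epsilon(s)>0$, independent of $\kk$, such that $\hat h(\Phi)>\epsilon$ whenever $\Phi$ generates a strongly irreducible subgroup which is not virtually solvable.
\end{thm}

\section{Birationality criteria}

From now on we fix $d\ge0$. Except in Proposition \ref{extension}, in this section we assume the following.

\begin{hyp}\label{hyp}
$X$ is of general type and has a complex linear representation $\rho$ with $d(\rho)\le d$.
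\end{hyp}

The hypothesis is inherited by generically finite covers of $X$, and by very general fibres of fibrations on them. We set
$$\nu=d(d+1)j(d)+2.$$
Thus $\nu=2$ in the generically large case. Note that a linear system is birational as soon as it separates all pairs of distinct points outside a countable union of proper subvarieties. Indeed, for a non-birational map, the locus of non-separated pairs has a component dominating both factors.

\subsection{Non-vanishing}
The next result is a variant of Koll\'ar's non-vanishing theorem \cite{K2}, and we prove it by his method.

\begin{prop}\label{NV}
For every big divisor $L$ on $X$, the divisor $L+(\nu-1)K_X$ has a non-zero section. In particular $H^0(kK_X+\alpha)\ne0$ for all $k\ge\nu$ and all numerically trivial $\alpha$. Hence $m(X)\le k+\nu$ whenever $|kK_X|$ is birational.
\end{prop}

\begin{proof}
Let $X_0$ be the canonical model (\cite{BCHM}). After blowing up we can write $K_X=P+E$ and $L\sim_\QQ A+\Theta$, where $P$ is the pull-back of $K_{X_0}$, $A$ is ample, and $E,\Theta$ are effective with simple normal crossing total support. Put $l=\nu-2$ and $N=A+lP$, and let
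$$M=L+(l+1)K_X-\lfloor\Theta+lE\rfloor\equiv K_X+\{\Theta+lE\}+N.$$
By Kawamata--Viehweg vanishing $h^0(M)=\chi(M)$, on $X$ and on all its finite \'etale covers. So it is enough to find a section of $M$ on one such cover.

Let $Z$ be a subvariety of dimension $k>0$ with finite monodromy, passing through a very general point. Since $\pi_1(X)=\pi_1(X_0)$ (\cite{T1}), its image in $X_0$ lies in a general fibre $W$ of the Shafarevich map of $X_0$. Now $W$ has canonical singularities and dimension at most $d$, and $K_W=K_{X_0}|_W$ is ample. As $|j(d)K_W|$ is birational, $P^k\cdot Z\ge j(d)^{-k}$. Therefore
\begin{equation}\label{small}
k\le d\qquad\text{and}\qquad N^k\cdot Z>(d(d+1))^k.
\end{equation}
The same holds for the subvarieties lying over $Z$ in any \'etale cover.

Fix $T\gg0$. The subvarieties of $A$-degree at most $T$ form a bounded family, so their monodromy groups fall into finitely many conjugacy classes. The image of $\rho$ is residually finite. Hence it has a finite quotient in which each of these groups that is infinite has image as large as we wish. On the corresponding cover, every subvariety with infinite monodromy has $A$-degree greater than $T$. In view of (\ref{small}), Theorem \ref{AS} applies there, with $c(k)=d(d+1)$ for $k\le d$ and $c(k)=\dim X(\dim X+1)$ for $k>d$.
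\end{proof}

\subsection{Morphisms to abelian varieties}
The following argument is due to Chen--Hacon \cite{CH2}.

\begin{prop}\label{abelian}
Let $a:X\to A$ be a morphism to an abelian variety, and let $F$ be a connected component of a very general fibre of $X\to a(X)$. Then
$$m(X)\le\max\{m(F),2\nu\}+\nu.$$
\end{prop}

\begin{proof}
The morphism $a$ factors through the canonical model. Kawamata--Viehweg vanishing on that model gives $H^i(A,a_*\omega_X^k\otimes\alpha)=0$ for $i>0$, $k\ge2$ and all $\alpha\in\Pico A$. In particular $h^0(kK_X+\alpha)$ does not depend on $\alpha$. By Proposition \ref{NV}, for $k\ge\nu$ a general point is not a base point of $kK_X+\alpha$, for general $\alpha$.

Let $k\ge\max\{m(F),2\nu\}$, and let $x\ne y$ be general points. Multiplying sections of $\nu K_X+\beta$ and $(k-\nu)K_X+\alpha-\beta$, with $\beta$ general, we see that $x$ is not a base point of $kK_X+\alpha$ for \emph{any} $\alpha$. Thus also the twists of $\mathcal K=a_*(\mathcal I_x\otimes\omega_X^k)$ by $\Pico A$ have no higher cohomology. By \cite[Prop. 2.13]{PP}, $\mathcal K$ is continuously globally generated. This means that, for every non-empty open $U\subset\Pico A$, the map $\bigoplus_{\alpha\in U}H^0(\mathcal K\otimes\alpha)\otimes\alpha^{-1}\to\mathcal K$ is surjective.

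Since $k\ge m(F)$, some local section of $\mathcal K$ near $a(y)$ does not vanish at $y$. Take for $U$ the set of $\alpha$ such that $y$ is not a base point of $\nu K_X-\alpha$. For some $\alpha\in U$ we get a section of $kK_X+\alpha$ vanishing at $x$ and not at $y$. Multiplying it by a section of $\nu K_X-\alpha$, we see that $|(k+\nu)K_X|$ separates $x$ and $y$.
\end{proof}

\subsection{Covers}

\begin{prop}\label{covers}
Let $X'\to X$ be surjective and generically finite of degree $e$.\\
(a) If it is an abelian \'etale cover, then $m(X)\le m(X')+2\nu$.\\
(b) Let $B$ be the reduced branch divisor of its Stein factorization. If $cK_X-B$ is pseudoeffective for an integer $c\ge0$, then
$$m(X)\le(2e-1)(c+\nu+1)\,m(X')+\nu.$$
\end{prop}

\begin{proof}
Let $\pi:X''\to X$ be the Stein factorization, and let $V_k=H^0(X'',k\pi^*K_X)$. Using a rational canonical form on $X$, we view $V_k$ as a subspace of $\CC(X')$.

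\smallskip\noindent{\bf Claim.} \emph{If $V_k$ is birational and $V_l$ spans $\CC(X')$ over $\CC(X)$, then $|(k+2l)K_X|$ is birational.}

\smallskip
Choose a basis $u_1,\dots,u_e\in V_l$ of $\CC(X')$ over $\CC(X)$. For $0\ne v\in V_k$, the matrix $T(v)=(\operatorname{Tr}(vu_iu_j))$ is invertible and has entries in $H^0((k+2l)K_X)$. Multiplication by $v/v'$ has matrix $T(v')^{-1}T(v)$. So its entries lie in the function field $\mathbb F$ of the image of the $(k+2l)$-canonical map. The elements of $\CC(X')$ whose matrices have entries in $\mathbb F$ form a subfield. It contains all the ratios $v/v'$, so it is $\CC(X')$. The elements of $\CC(X)$ have scalar matrices, whence $\mathbb F=\CC(X)$. This proves the Claim.

In case (a), $\pi_*\OO_{X'}$ is a sum of torsion line bundles $\alpha$, and $H^0(\nu K_X+\alpha)\ne0$ for each of them. Hence the Claim applies with $l=\nu$ and any $k\ge m(X')$.

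In case (b), $(c+\nu)K_X-B$ has a section by Proposition \ref{NV}. Since $K_{X''}\le\pi^*(K_X+B)$, the system $V_k$ is birational for $k=(c+\nu+1)m(X')$. A general ratio $v/v'$ is then a primitive element of $\CC(X')/\CC(X)$, so the Claim applies with $l=(e-1)k$.
\end{proof}

\subsection{Extension from fibres}
The last criterion is a multi-point version of an argument of Koll\'ar \cite{K1}.

\begin{prop}\label{extension}
Let $f:X\to Y$ be a fibration with general fibre of general type, and let $n=\dim Y>0$. Let $H$ be a nef $\QQ$-divisor on $Y$ such that $K_Y-H$ is big, and let $k\ge2$. There is a dense open $U\subset Y$ such that the restriction
$$H^0(X,kK_X)\to\bigoplus_{y\in Z}H^0(F_y,kK_X|_{F_y})$$
is surjective for every finite $Z\subset U$ with $(k-1)\,\varepsilon(H;Z)\ge n$.
\end{prop}

\begin{proof}
We can assume that $f_*\omega_X^k\ne0$, and we are free to blow up $X$ and $Y$. By \cite[Lemma 7.3]{Vie} we can assume that every divisor whose image in $Y$ has codimension at least $2$ is exceptional over a smooth model of $X$. Adding an effective sum $E$ of such divisors does not change $H^0(kK_X)$.

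Write $K_Y-H\sim_\QQ A+D_0$, with $A$ ample and $D_0$ effective. Let $\mathfrak b$ be the base ideal of $kK_X$ relative to $f$. The sheaf $f_*\omega_{X/Y}^k$ is weakly positive (\cite[Thm. III]{Vie}), and $K_X$ is $f$-big. Hence, for a suitable $E$ as above, the $\QQ$-divisor
$$M=(k-1)(K_{X/Y}+f^*A)+E$$
is big, and for some large and divisible $l$ the base ideal of $|lkM|$ contains $\mathfrak b^{l(k-1)}$ over a dense open $U$. Take $\frac1{lk}$ times a general member of $|lkM|$, and perturb it slightly using a decomposition of $M$ as ample plus effective. We get an effective $\Delta_0$ such that $M-\Delta_0$ is ample and $\J(\Delta_0)\supset\mathfrak b$ over $U$. With $\Delta=\Delta_0+(k-1)f^*D_0$ we have
$$(k-1)K_X+E\equiv\Delta+(\text{ample})+(k-1)f^*H.$$
Shrink $U$ so that it misses $D_0$ and $f(E)$, and so that over $U$ the morphism $f$ is smooth, $f_*\omega_X^k$ commutes with base change, and a log resolution of $\Delta$ is log smooth.

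Let $Y'\to Y$ be the blow-up of $Z$, with exceptional divisor $E_Z$. Let $\mu:X'=X\times_YY'\to X$ and $f':X'\to Y'$ be the projections, and let $E'=f'^*E_Z$. Since $K_{X'}=\mu^*K_X+(n-1)E'$,
$$\mu^*(kK_X+E)-E'\equiv K_{X'}+\mu^*\Delta+\mu^*(\text{ample})+f'^*((k-1)H-nE_Z).$$
The last term is nef. By Nadel vanishing, all sections of the sheaf $\J(\mu^*\Delta)\otimes\mu^*\OO_X(kK_X+E)\otimes\OO_{E'}$ lift to $X'$. By log smoothness, $\J(\mu^*\Delta)\supset\mathfrak b\OO_{X'}$ near $E'$. Finally, a section of $kK_X$ on $F_y$ extends over a neighbourhood of $y$, and the extension lies in $\mathfrak b$. So it defines a section of the above sheaf, and therefore lifts.
\end{proof}

\section{On the Seshadri constants of period images}

\subsection{Statement}
In this section $X$ is any variety with a representation of the following kind.

\begin{hyp}\label{hodge}
$\kk$ is a totally real number field of degree $g$, and $S$ is an absolutely simple adjoint $\kk$-group of dimension $s$, with Lie algebra $\s$. We are given $\sigma:\pi_1(X)\to S(\kk)$, with image $\Gamma$, such that:\\
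(a) $\Gamma$ is Zariski dense in $\Res_{\kk/\QQ}S$ and preserves an $\OO_\kk$-lattice in $\s$;\\
(b) for each $\iota:\kk\to\RR$, the local system $\s_\iota=\s\otimes_\iota\RR$ underlies a variation of Hodge structure of weight $0$, compatible with the bracket and polarized by the Killing form.
\end{hyp}

Then $\s$ underlies a polarized integral variation. Its period map is
$$\varphi:\widetilde X\to D=\prod_{\iota\in\Sigma}D_\iota,$$
where $\Sigma$ is the set of $\iota$ such that $S_\iota(\RR)$ is not compact, and $D_\iota$ is an orbit of $S_\iota(\RR)^0$. For $I\subset\Sigma$ we denote by $\varphi_I$ the projection to $D_I=\prod_{\iota\in I}D_\iota$, and we put $\delta_I=\dim D_I\le s|I|$. The group $\Gamma$ acts properly discontinuously on $D$.

Choose a torsion-free normal subgroup $\Gamma_1\subset\Gamma$ of finite index. Let $G=\Gamma/\Gamma_1$, and let $X_1\to X$ be the corresponding \'etale cover. The base of the Stein factorization of $X_1\to\Gamma_1\backslash D$ is Moishezon. Passing to $G$-equivariant smooth projective models, we get
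$$X_1'\xrightarrow{\ f\ }Y\longrightarrow\Gamma_1\backslash D,$$
where $f$ is a fibration and the second map is generically immersive. We also write $\varphi$ for the period map of $Y$, and we put $n=\dim Y>0$. The variety $Y$ is of general type (\cite{BC}).

The action of $G$ on $Y$ is faithful. Indeed, an element acting trivially has a lift to $\Gamma$ fixing $\varphi(\widetilde X)$ pointwise. Such lifts form a finite normal subgroup of $\Gamma$, which is trivial because $S$ is adjoint.

\begin{thm}\label{seshadri}
There is $c>0$, depending only on $s$, with the following property. After an equivariant blow-up of $Y$, there is a nef $\QQ$-divisor $H$ such that $K_Y-H$ is big and
$$\varepsilon(H;G\cdot y)\ge c\,n\qquad\text{for very general }y\in Y.$$
\end{thm}

\subsection{General position of the factors}

\begin{lem}\label{rank}
For every $I\subset\Sigma$, the generic rank of $\varphi_I$ is $\min\{n,\delta_I\}$.
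\end{lem}

\begin{proof}
Let $Z\subset Y$ be a positive-dimensional subvariety through a very general point $y$. The period map is not constant on $Z$, so its monodromy is infinite. By Lemma \ref{normal} it is Zariski dense in the $\QQ$-simple group $\Res_{\kk/\QQ}S$. The complex points of this group act transitively on $\check D$. Hence the period image of $Z$ is Zariski dense in $\check D$.

Suppose that the rank is smaller than both $n$ and $\delta_I$. Then the fibre of $\varphi_I$ through a lift of $y$ has positive dimension and codimension less than $\delta_I$. It is the preimage of $\{\text{point}\}\times\check D_{\Sigma\setminus I}$, which has codimension $\delta_I$. Theorem \ref{AxS} gives a subvariety $Z$ contradicting the previous paragraph.
\end{proof}

In particular, if $n\ge s$ then each $\varphi_\iota$ is generically submersive. By Griffiths transversality, the Hodge structure on $\s_\iota$ then has only the types $(-1,1)$, $(0,0)$, $(1,-1)$. Thus $D_\iota$ is the symmetric space of $S_\iota(\RR)$, and it is Hermitian. In this case we endow $D_\iota$ with the metric given by the Killing form, and $D$ with the product metric. We write $d_\gamma(p)$ for the distance between $p$ and $\gamma p$.

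\subsection{Existence of a thick point}
We first give a linear test for Zariski density. By Jordan's theorem, the irreducible representations of the finite subgroups of $S(\CC)$ have dimension at most some $J(s)$. Fix an irreducible representation $W$ of $S(\CC)$ with $\dim W>\max\{J(s),s\}$, and let
$$\E=\End(\s_\CC)\times\End(W),\qquad e=\dim\E.$$
We can choose $W$ so that $e$ is bounded in terms of $s$.

\emph{A subgroup of $S(\CC)$ spans $\E$ if and only if it is Zariski dense.} Indeed, a dense subgroup spans $\E$ by Burnside's theorem. Conversely, a subgroup spanning $\E$ is irreducible on $W$, hence infinite. It is also irreducible on $\s_\CC$, so the Lie algebra of its Zariski closure is $\s_\CC$.

With $\epsilon=\epsilon(s)$ as in Theorem \ref{gap}, set
$$R=\frac{\epsilon}{e}\sqrt g.$$

\begin{lem}\label{margulis}
Assume $n\ge s$. For every $p\in D$, the elements $\gamma\in\Gamma$ with $d_\gamma(p)\le R$ generate a proper subalgebra of $\E$.
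\end{lem}

\begin{proof}
Otherwise a set $\Phi$ of at most $e$ of them generates $\E$, and so generates a Zariski dense subgroup. We estimate $\hat h(\Phi)$ in the adjoint representation. The finite places and the real places outside $\Sigma$ do not contribute, because $\Gamma$ is bounded there. At $\iota\in\Sigma$ we use the Euclidean norm on $\s_\iota$ defined by $p_\iota$. For this norm $\log\|\Ad\gamma\|\le\operatorname{dist}(p_\iota,\gamma p_\iota)$, by the Cartan decomposition. By the Cauchy--Schwarz inequality,
$$\hat h(\Phi)\le\frac1g\sum_{\gamma\in\Phi}\sum_{\iota\in\Sigma}\operatorname{dist}(p_\iota,\gamma p_\iota)\le\frac1{\sqrt g}\sum_{\gamma\in\Phi}d_\gamma(p)\le\epsilon.$$
This contradicts Theorem \ref{gap}.
\end{proof}

\begin{prop}\label{thick}
If $n\ge es$, there is a point $p\in\varphi(\widetilde X)$ such that $d_\gamma(p)>R/2$ for all $\gamma\in\Gamma\setminus\{1\}$.
\end{prop}

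\begin{proof}
Suppose not. For $x\in\widetilde X$ and $t\in(R/2,R)$, let $\A_{<t}(x)$ and $\A_{\le t}(x)$ be the subalgebras of $\E$ generated by the $\gamma\in\Gamma$ with $d_\gamma(\varphi(x))<t$ and $d_\gamma(\varphi(x))\le t$ respectively. They are proper by Lemma \ref{margulis}. By assumption they contain a non-trivial element of $\Gamma$. Fix distinct numbers $t_1,\dots,t_e\in(R/2,R)$, and let
$$\widetilde V_j=\{x\in\widetilde X\mid\A_{<t_j}(x)=\A_{\le t_j}(x)\}.$$
For a given $x$, the dimension of $\A_{<t}(x)$ jumps at fewer than $e$ values of $t$. So the sets $\widetilde V_j$ cover $\widetilde X$. Since the action of $\Gamma$ is proper, for $x'$ close to $x$ we have
$$\A_{<t}(x)\subset\A_{<t}(x')\subset\A_{\le t}(x')\subset\A_{\le t}(x).$$
Hence $\widetilde V_j$ is open, and $\A_{<t_j}$ is locally constant on it. The construction is equivariant, so the $\widetilde V_j$ descend to an open cover $V_1,\dots,V_e$ of $X$.

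The monodromy group of a connected component of $V_j$ normalizes one of the algebras $\A=\A_{<t_j}(x)$. The normalizer of $\A$ is a \emph{proper} algebraic subgroup of $S(\CC)$. Indeed, otherwise $\A$ would contain all conjugates of a non-trivial element, hence all of $S(\CC)$, and it would be equal to $\E$. So the monodromy of each component of $V_j$ is not Zariski dense in $S$. Being a subgroup of $S(\kk)$, it is not Zariski dense in any $S_\iota$.

Let $v_\iota$ be the closed form on $X$ obtained by pulling back the volume form of $D_\iota$. By Lemma \ref{appendix} of the Appendix, $v_\iota$ is exact on $V_j$, for all $\iota\in\Sigma$ and all $j$. Since $|\Sigma|\ge n/s\ge e$, we can choose a set $I=\{\iota_1,\dots,\iota_e\}$ of $e$ elements of $\Sigma$. The class of $v_{\iota_j}$ lifts to $H^*(X,V_j;\RR)$. Therefore the class of
$$v=v_{\iota_1}\wedge\dots\wedge v_{\iota_e}$$
lifts to $H^*(X,V_1\cup\dots\cup V_e;\RR)=0$, and $v$ is exact.

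On the other hand $\delta_I\le es\le n$, so the holomorphic map $\varphi_I$ is generically submersive by Lemma \ref{rank}. As $v$ is the pull-back of the volume form of $D_I$, it is a non-zero positive form. Thus $\int_Xv\wedge\omega^{\dim X-\delta_I}>0$ for a K\"ahler form $\omega$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{seshadri}}
We distinguish two cases.

\smallskip\noindent($a$) $n<es$. Let $M=M(es)$ be as in Theorem \ref{bounded}(b). After an equivariant blow-up, the moving part $H'$ of $H^0(Y,MK_Y)^G$ is free. The general fibres of the associated morphism are the reduced $G$-orbits. Hence $\varepsilon(H';G\cdot y)\ge1$ for general $y$. Take $H=H'/2M$. Then $K_Y-H$ is big, and $\varepsilon(H;G\cdot y)\ge n/(2Mes)$.

\smallskip\noindent($b$) $n\ge es$. Let $L_\iota$ be the line bundle on $Y$ induced by the canonical bundle of $D_\iota$, and let $L=\sum_{\iota\in\Sigma}L_\iota$. The Killing metric has Ricci curvature $-1/2$. So $c_1(L)$ is represented by $\kappa\,\varphi^*\omega_D$, where $\omega_D$ is the K\"ahler form and $\kappa>0$ is an absolute constant. In particular $L$ is nef.

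Let $t=\lfloor n/s\rfloor$, so that $n/2s\le t\le|\Sigma|$. If $|I|=t$ then $\delta_I\le n$, and by Lemma \ref{rank} the map $\varphi_I^*\Omega_{D_I}\to\Omega_Y$ is injective. By Theorem \ref{CP}(a), $K_Y-\sum_{\iota\in I}L_\iota$ is pseudoeffective. Averaging over all such $I$, we see that $K_Y-\frac t{|\Sigma|}L$ is pseudoeffective. Since $K_Y$ is big, so is $K_Y-H$, where
$$H=\frac t{2|\Sigma|}\,L.$$

The condition in Proposition \ref{thick} is open. So it holds at a point $p$ lying over a point $y\in Y$ at which the period map is immersive. The balls of radius $R/4$ centred at the points $\gamma p$, $\gamma\in\Gamma$, are pairwise disjoint. They project to $|G|$ disjoint embedded balls in $\Gamma_1\backslash D$, centred at the images of the points of $G\cdot y$.

Now $D$ is simply connected with non-positive sectional curvature. By the monotonicity formula for minimal surfaces, an analytic curve in a ball of radius $R/4$ has area at least $\pi(R/4)^2$ times its multiplicity at the centre (compare \cite{HT}). Hence, for every curve $C\subset Y$,
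$$L\cdot C\ \ge\ \kappa\pi\frac{R^2}{16}\sum_{z\in G\cdot y}\mult_zC.$$
Thus $\varepsilon(L;G\cdot y)\ge c_1g\ge c_1|\Sigma|$, where $c_1=\kappa\pi\epsilon^2/16e^2$. It follows that
$$\varepsilon(H;G\cdot y)\ge\frac{c_1t}2\ge\frac{c_1}{4s}\,n.$$
A class which is nef on one member of a family is nef on the very general member (\cite[Prop. 1.4.14]{La}). Applying this to the blow-ups of the free $G$-orbits, we get the same inequality for very general $y$. \qed

\section{Proof of the Theorem}

Throughout this section $X$ satisfies Hypothesis \ref{hyp}.

\subsection{Solvable monodromy}

\begin{prop}\label{solvable}
If the image $\Gamma$ of $\rho$ is solvable of derived length at most $\ell$, then
$$m(X)\le\max\{j(d),2\nu\}+3\nu\ell.$$
\end{prop}

\begin{proof}
If $\ell=0$ then $\dim X\le d$, and we are done. Otherwise write $\Gamma/[\Gamma,\Gamma]=\Lambda\oplus T$, with $\Lambda$ free and $T$ finite. Let $X'\to X$ be the \'etale cover with group $T$. The homomorphism $\pi_1(X')\to\Lambda$ factors through the fundamental group of the Albanese variety of $X'$. Hence a component $F$ of a very general Albanese fibre has monodromy contained in $[\Gamma,\Gamma]$. By Propositions \ref{covers}(a) and \ref{abelian}, $m(X)\le\max\{m(F),2\nu\}+3\nu$. We conclude by induction on $\ell$.
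\end{proof}

\subsection{Removing a simple factor}

\begin{prop}\label{simple}
Let $S$ be a simple adjoint group of dimension $s$, and let $\sigma:\pi_1(X)\to S(\CC)$ have Zariski dense image. Then some generically finite cover of $X$ has a fibration whose very general fibre $F$ has finite monodromy under $\sigma$ and satisfies
$$m(X)\le C\,m(F),$$
where $C$ depends only on $s$ and $d$.
\end{prop}

\begin{proof}
We view $S$ as a split group over $\QQ$. Let $\mathcal C$ be an irreducible component of $\operatorname{Hom}(\pi_1(X),S)$ containing $\sigma$, and let $\tau\in\mathcal C(\CC)$ be generic over $\overline\QQ$. Then $\ker\tau\subset\ker\sigma$, and $\Ad\tau$ is irreducible. So the image of $\tau$ is infinite and irreducible on the Lie algebra, hence Zariski dense. It is enough to prove the statement for $\tau$. Thus we assume that $\sigma$ is generic in $\mathcal C$, and we distinguish two cases.

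\smallskip\noindent($a$) \emph{Some trace $\tr\Ad\sigma(\gamma)$ is not an algebraic integer.} The representation is defined over a finitely generated field. We can embed this field in a finite extension $K$ of some $\QQ_p$, in such a way that the trace has absolute value greater than $1$. Then $\sigma$ becomes a Zariski dense unbounded representation in $S(K)$. Let $X^{sp}$ and $\eta_1,\dots,\eta_N$ be as in Theorem \ref{spectral}, and let $X'$ be a resolution of $X^{sp}$. Its degree over $X$ is at most $N!$.

The $\eta_i$ are holomorphic $1$-forms on $X'$. So they vanish on a component $F$ of a very general fibre of the Albanese map of $X'$, and $\sigma(F)$ is bounded. It is also normal in $\Gamma'=\sigma(\pi_1(X'))$, which is Zariski dense and unbounded. If $\sigma(F)$ were infinite, it would be Zariski dense. Its $\OO_K$-span would then be a lattice in $\End(\s_K)$, invariant under conjugation by $\Gamma'$, and $\Gamma'$ would be bounded. Hence $\sigma(F)$ is finite.

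A ramification divisor of $X^{sp}\to X$ is fixed pointwise by a non-trivial element of the Galois group. Therefore two distinct $\eta_i$ agree along it, as sections of $\pi^*\Omega_X$. So the Galois invariant section
$$0\ne\prod_{i\ne j}(\eta_i-\eta_j)\in H^0(X,\operatorname{Sym}^{N(N-1)}\Omega_X)$$
vanishes along the branch divisor $B$. By Theorem \ref{CP}(b), $N(N-1)K_X-B$ is pseudoeffective. The required bound follows from Proposition \ref{covers}(b) and from Proposition \ref{abelian} applied to $X'$.

\smallskip\noindent($b$) \emph{All traces $\tr\Ad\sigma(\gamma)$ are algebraic integers.} Let us check Hypothesis \ref{hodge}. Since $\sigma$ is generic, the traces are constant on $\mathcal C$. So all points of $\mathcal C$ have isomorphic adjoint representations, and by Zariski density they differ from $\sigma$ by automorphisms of $S$. The outer automorphism group is finite, hence $\mathcal C$ is a single conjugacy class. Since $\sigma$ lies on no other component, it is rigid, and so are its conjugates under $\operatorname{Aut}(\CC)$.

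By \cite[Lemmas 4.4 and 4.5]{Si}, each of these conjugates takes values in a real form of $S$, and its adjoint local system underlies a real variation as in Hypothesis \ref{hodge}(b). In particular the number field $\kk$ generated by the traces is totally real. By \cite{Vin}, the image $\Gamma$ of $\sigma$ lies in a $\kk$-form of $S$. By Zariski density, this $\kk$-form induces the above real forms.

Since the trace form is non-degenerate, integrality of the traces shows that the $\OO_\kk$-span of $\Ad\Gamma$ is an order. Hence $\Gamma$ preserves a lattice. Finally, suppose that $\Gamma$ is not Zariski dense in $\Res_{\kk/\QQ}S$. By Goursat's lemma two distinct embeddings of $\kk$ would give isomorphic adjoint representations. They would then agree on all traces, which is absurd.

Let $f:X_1'\to Y$, $G$, $H$ and $c$ be as in Theorem \ref{seshadri}. A very general fibre $F$ of $f$ has trivial monodromy under $\sigma$. Let $k\ge\max\{m(F),1+2/c\}$, and let $x\ne x'$ be very general points of $X$. Their preimages in $X_1'$ lie over two free orbits $G\cdot y$ and $G\cdot y'$, possibly equal. For $Z=G\cdot y\cup G\cdot y'$ we have $\varepsilon(H;Z)\ge cn/2$. By Proposition \ref{extension} the restriction
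$$H^0(X_1',kK_{X_1'})\to\bigoplus_{z\in Z}H^0(F_z,kK_{F_z})$$
is surjective. Taking $G$-invariants, we see that $H^0(X,kK_X)$ surjects onto $H^0(kK_{F_y})\oplus H^0(kK_{F_{y'}})$ if the orbits are distinct, and onto $H^0(kK_{F_y})$ if they are equal. In the latter case both $x$ and $x'$ lift to $F_y$. Since $k\ge m(F)$, in either case $|kK_X|$ separates $x$ and $x'$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{A}}
Let $\mathbf G\subset\GL_r(\CC)$ be the Zariski closure of the image of $\rho$. We bound $m(X)$ in terms of $r$, $d$ and $\dim\mathbf G$, by induction on $\dim\mathbf G\le r^2$. By Proposition \ref{covers}(b), with $B=0$, we may replace $X$ by an \'etale cover whose degree is bounded in terms of $r$.

Assume first that $\mathbf G^0$ is solvable. There is a finite subgroup $\Phi$ with $\mathbf G=\mathbf G^0\Phi$ (\cite[Lemme 5.11]{BS}). By Jordan's theorem, $\Phi$ has an abelian subgroup $\Phi_0$ of index bounded in terms of $r$. The group $\mathbf G^0\Phi_0$ is solvable of derived length at most $r+1$. We pass to the corresponding cover and apply Proposition \ref{solvable}.

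Otherwise, let $\mathfrak l\ne0$ be the quotient of the Lie algebra of $\mathbf G$ by its radical. The index of $\operatorname{Aut}(\mathfrak l)^0$ in $\operatorname{Aut}(\mathfrak l)$ is bounded in terms of $r$. So, after passing to a cover of bounded degree, $\mathbf G$ surjects onto a simple adjoint group $S$, with $\dim S\le r^2$. We apply Proposition \ref{simple} to the induced representation in $S(\CC)$, obtaining $F$ with $m(X)\le C\,m(F)$. The variety $F$ is of general type, and $d(\rho|_{\pi_1(F)})\le d$. The Zariski closure of $\rho(F)$ has finite image in $S$, so its dimension is smaller than $\dim\mathbf G$. By induction $m(F)$ is bounded, and hence so is $m(X)$. \qed

\section{Appendix: a lemma on the volume form of a symmetric space}

Let $S$ be a simple adjoint group over $\RR$, with $S(\RR)$ non-compact. Let $D$ be its symmetric space, and let $v$ be the volume form of $D$.

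\begin{lem}\label{appendix}
Let $\Lambda\subset S(\RR)$ be a subgroup which preserves the orientation of $D$ and is not Zariski dense. Then $v$ has a $\Lambda$-invariant primitive.
\end{lem}

\begin{proof}
Let $H$ be the Zariski closure of $\Lambda$.

Assume first that $H^0$ is not reductive. By \cite{BoT}, $H$ is contained in a proper parabolic $\RR$-subgroup $P$. The group $P(\RR)$ acts transitively on $D$ and fixes a point at infinity. The gradient $\xi$ of the corresponding Busemann function is $P(\RR)$-invariant, so $\operatorname{div}\xi$ is a constant $\lambda$. The Busemann function is convex. Hence $\lambda=0$ would force $\xi$ to be parallel, which is impossible because $D$ has no Euclidean factor. So $\lambda^{-1}\,\xi\lrcorner\,v$ is an invariant primitive of $v$.

Assume now that $H^0$ is reductive. By \cite{Mo}, $H(\RR)$ is stable under a Cartan involution, with decomposition $\s=\mathfrak k\oplus\mathfrak p$ and fixed point $o\in D$. Hence $H(\RR)$ preserves the totally geodesic submanifold $D'=\exp(\mathfrak h\cap\mathfrak p)\cdot o$. Since $\mathfrak p$ generates $\s$, we have $\dim D'<\dim D$. The nearest point projection $q:D\to D'$ is joined to the identity by the geodesic homotopy, which is smooth and $\Lambda$-equivariant. The homotopy formula then gives an invariant primitive of $v-q^*v=v$.
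\end{proof}

\end{document}
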